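# Polylogarithmic Smoothed Complexity of a Target-Following Method for Linear Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study linear programs with $n$ inequalities and $d$ variables in the smoothed model of Spielman and Teng, where arbitrary rows of norm at most one are perturbed by Gaussian noise of standard deviation $\sigma$. We construct a regularized target-following method which, with probability $1-\delta$, finds an exact optimal basis whenever one exists. Its number of iterations is polynomial in $\ln n$, $1/\sigma$ and $1/\delta$. Each iteration performs a constant number of $d\times d$ matrix inversions and a logarithmic number of matrix-vector products. The method needs no starting point, and nothing is assumed about the ratio $n/d$ or the size of the solution. To our knowledge, all earlier bounds on the number of sequential steps in this model grow at least as $\sqrt d$.

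## 1. Introduction

**Motivation.** Interior-Point Methods (IPM) solve a linear program with $n$ inequalities in $O(\sqrt n\ln\frac1\epsilon)$ Newton steps [19]. With $d$ variables, the factor $\sqrt n$ can be replaced by $\sqrt d$, up to logarithms [14]. The observed counts are far smaller.

A recent example is Nesterov's parabolic target-following method with second-order prediction [17], which builds on [16]. It has the usual global bound, converges cubically near a non-degenerate solution, and can be stopped by a basis test. On random problems with up to 1024 variables it needs fewer than twenty predictor steps on average, and the counts are well fitted by a product of two logarithms of the dimensions. Local convergence does not explain this, since it says nothing about the time needed to approach the solution.

Smoothed analysis [22] was designed for gaps of this kind. Consider the pair
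$$
\max\{\langle c,x\rangle:\ Ax+s=b,\ s\ge0\},\qquad \min\{\langle b,y\rangle:\ A^Ty=c,\ y\ge0\}, \tag{1.1}
$$
with $A\in\mathbb R^{n\times d}$ and $n\ge d$. We use the standard model [22, 3].

**Assumption 1.** The unit vector $c$ is arbitrary. The matrix $\tilde A=(A,b)$ has independent Gaussian entries of standard deviation $\sigma\in(0,1]$. Its mean is an arbitrary matrix with rows of norm at most one.

In this model, the best bound known to us for the Simplex Method is $O(\sigma^{-1/2}d^{11/4}\ln^{7/4}n)$ pivots [3]. For IPM, Dunagan, Spielman and Teng [7, 23] obtained $O(\sqrt n\ln\frac n\sigma)$ iterations. In their analysis the noise improves the logarithm and leaves the square root in place. The average-case bounds of [1, 10] are also polynomial in the dimension. Jiang, Kyng and Zöcklein [13] recently reduced the worst-case number of matrix inversions to a logarithm, but each inversion is followed by about $n^2$ sequential coordinate updates.

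We remove the square root. With probability at least $1-\delta$, our method finds an optimal basis of (1.1), whenever one exists, in
$$
O\Big(\Big(\frac1\sigma\ln\frac{2n}{\sigma\delta}\Big)^{C}\delta^{-2}\Big) \tag{1.2}
$$
iterations, where $C$ is an absolute constant (Theorem 3). The same bound holds for the total number of matrix-vector products and for the parallel depth. Thus, if $1/\sigma$ and $1/\delta$ are polylogarithmic in $n$, so is the whole sequential complexity.

The result has limits. The exponent $C$ is large, so (1.2) improves on $\sqrt d$ only when $1/\sigma$ is below a small power of $d$. In that range the noise in a row has a larger norm than the mean, although along a fixed direction the mean can exceed the noise by the factor $1/\sigma$. The method is a theoretical one and differs from those of [17]. It does not distinguish infeasible problems from unbounded ones.

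The proof has three ingredients.

- The targets for the products $s_iy_i$ are concentrated on the indices whose status is still undecided. If there are $k$ of them, the squared length of the tangent direction is about $k$ rather than $n$.
- The conditional law of the data, given the current point, is explicit. It shows that the noise spreads the tangent direction evenly, so that no coordinate moves fast.
- This requires a balance between the primal and dual scales. A fixed-point theorem provides a balanced curve in a four-dimensional control space, and the method finds it by exploring a small grid.

Several tools are borrowed. Target following comes from [11, 16], primal-dual regularization is studied in [8], weights emphasizing the important constraints in [14], and high-power kernels in [18]. The termination test is that of [17]. Conditioning on a solution by the Kac–Rice formula is used for empirical risks in [15, 2]. Step 2 in the proof of Theorem 2 adapts the test-projection argument of Rudelson and Vershynin [21].

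**Contents.** Section 2 presents the method, and Section 3 collects properties of the perturbed data. Section 4 gives deterministic bounds for the tangent direction. Section 5 derives the conditional law, and Section 6 uses it to prove dimension-free bounds. Section 7 establishes global convergence and finite termination.

**Notations.** We work in exact real arithmetic with square roots. The rows of $A$ are $a_i^T$, and $A_J$ consists of the rows with indices in $J$. We write $e_i$ for coordinate vectors and $\|u\|_M^2=\langle Mu,u\rangle$. The letter $C$ denotes positive absolute constants. For $\delta\in(0,1)$, put
$$
L=C_0+\ln\frac n{\sigma\delta},\qquad \Theta=\frac L\sigma,
$$
where $C_0$ is large compared with all other absolute constants. The letter $K$ denotes quantities of the form $\Theta^C$. Both $C$ and $K$ may change from one occurrence to the next. An event is *negligible* if its probability is at most $e^{-L^2+CL}$. A union of $e^{CL}$ negligible events is negligible.

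## 2. Target-following scheme

Let $p$ be the power of two in $[\Theta^3,2\Theta^3)$, and let $R=e^{C_1L}$ with a large constant $C_1$. The control variable $w=(\alpha,\beta,\epsilon_1,\epsilon_2)$ ranges over the box
$$
R^{-16}\le\alpha\le R^2,\qquad R^{-16}\le\beta\le2,\qquad \frac1{4np^2}\le\epsilon_1,\epsilon_2\le\frac4{p^2}. \tag{2.1}
$$
It defines the scales and the functions
$$
\tau=\frac1{R\sqrt\beta},\qquad\theta_0=\frac1{R\sqrt\alpha},\qquad\theta=\theta_0+\beta\epsilon_1,
$$
$$
\varphi_q(t)=\frac t{t^{1/p}+t^q},\qquad \psi(t)=\frac{\epsilon_1+\epsilon_2\varphi_1(t)+\varphi_p(t)}t,\qquad t>0 .
$$
We assign to $w$ the solution of the system
$$
A^Ty+\alpha x=\tau c,\qquad Ax+s=\theta b+\beta y,\qquad s_i=\psi(y_i),\quad y_i>0 . \tag{2.2}
$$
The main part of the target for $s_iy_i$ is the bump $\varphi_p(y_i)$, which is small unless $y_i$ is of order one.

Eliminating $x$ and $s$, we get
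$$
F(y):=\theta b-\tfrac1\alpha A(\tau c-A^Ty)+\beta y-\psi(y)=0 .
$$
The map $F$ is the gradient of a $\beta$-strongly convex function that blows up at the boundary of the positive orthant. Hence the solution $y(w)$ exists, is unique, and is smooth in $w$ and in the data. Denote
$$
\rho_i=-\psi'(y_i),\qquad D=\operatorname{Diag}\Big(\frac1{\rho_i+\beta}\Big),\qquad H=\alpha I+A^TDA,\qquad H_*=D^{-1}+\tfrac1\alpha AA^T .
$$
Then $F'(y)=H_*$ and $H_*^{-1}=D-DAH^{-1}A^TD$.

Each of the three terms of $\psi$ has logarithmic slope in $[-p,-1/p]$. The following facts are immediate, and we use them freely:
$$
\frac{s_i}{py_i}\le\rho_i\le\frac{ps_i}{y_i},\qquad\Big|\frac{d\ln|\psi'|}{d\ln t}\Big|\le3p,\qquad \psi(t)\ge\tfrac12\ \ (t\le1),\qquad\psi(t)\le1\ \ (t\ge1). \tag{2.3}
$$
In particular, $s_i+y_i\ge\frac12$. Also $\varphi_1,\varphi_p\le1$ and $\varphi_p\le2\varphi_1$. For $t\le1$, both functions lie between $\frac12t^{1-1/p}$ and $t^{1-1/p}$. For $\epsilon_1\le t\le1$, we have $t^{-1/p}\le1+CL/p\le2$.

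The *corrector* takes $w$ and a point $\hat y>0$. Let $\hat\psi_i$ coincide with $\psi$ on the interval $|t/\hat y_i-1|\le\frac1{4p}$, and extend it by its tangents outside. Let $\hat F$ be $F$ with these functions in place of $\psi$, and let $\hat H_*=F'(\hat y)$. Starting from $\hat y$, the corrector makes $CL$ steps
$$
y\leftarrow y-\tfrac13\hat H_*^{-1}\hat F(y).
$$
It *accepts* the result if $y>0$ and $\|F(y)\|\le\beta\min_iy_i/(100p)$.

**Lemma 1.** *An accepted point satisfies $|\ln(y_i/y_i(w))|\le\frac1{50p}$ for all $i$. Suppose that $\|A\|$, $y_i(w)$ and $1/y_i(w)$ are at most $e^{CL}$, and that $|\ln(\hat y_i/y_i(w))|\le\frac1{5p}$ for all $i$. Then the result is accepted.*

**Proof:** Strong convexity gives $\|y-y(w)\|\le\|F(y)\|/\beta$, which proves the first claim.

In the second, $y(w)$ lies well inside the intervals, so it is the zero of $\hat F$. By (2.3), $e^{-1}\hat H_*\preceq\hat F'\preceq e\hat H_*$ everywhere. Hence each step contracts the error in the $\hat H_*$-norm by the factor $0.9$. The eigenvalues of $\hat H_*$ lie in $[e^{-CL},e^{CL}]$, so $O(L)$ steps suffice. $\square$

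In logarithmic coordinates, divide each side of (2.1) into equal pieces of length between $h/2$ and $h$. The step $h$ is fixed in Section 7. We obtain a grid with $O((L/h)^4)$ nodes.

> **Grid Target-Following Method (2.4)**
>
> **Initialization.** At each node with $\alpha=R^2$ and $\beta\ge\frac14$, find the root $\eta\in[\frac14,2]$ of $\psi(\eta)=\beta\eta$ by bisection, with accuracy $p^{-2}$. Run the corrector from $(\eta,\dots,\eta)$.
>
> **Iteration.** Take an unprocessed node that has an accepted point $y$. If there is none, report that (1.1) has no optimal solution.
>
> **a)** Let $B$ index the $d$ largest components of $y$. If $A_B$ is invertible, $AA_B^{-1}b_B\le b$ and $A_B^{-T}c\ge0$, return $B$.
>
> **b)** Run the corrector from $y$ at each adjacent node that has no accepted point yet.

A returned basis is always optimal.

## 3. Properties of the perturbed data

**Lemma 2.** *Outside an event of probability $\delta/4$, if (1.1) has an optimal solution, then it has an optimal basis $B$ with*
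$$
\|x^*\|,\ \|y^*\|,\ \|A_B^{-1}\|\le R,\qquad y_i^*\ge R^{-1}\ \ (i\in B),\qquad s_i^*\ge R^{-1}\ \ (i\notin B). \tag{3.1}
$$

**Proof:** Each step below discards a small multiple of $\delta$ in probability.

First we perturb $c$. Let $g$ be an independent standard Gaussian vector, $\sigma_1=e^{-CL}$ and $M=I+\sigma_1gc^T$. The program $(AM^T,b,Mc)$ differs from (1.1) by a change of variables close to the identity. For $\|g\|\le e^L$, Pinsker's inequality bounds the total variation distance between the laws of $AM^T$ and $A$ by $e^{CL}\sigma_1$. So we may assume that $c$ carries independent noise of deviation $\sigma_1$. Optimal solutions are then almost surely unique and non-degenerate.

The main theorem of [7] applies when the mean of $(A,b,c)$ has Frobenius norm at most one and all entries are perturbed with deviation $\sigma'\le(nd)^{-1/2}$. It states that, with probability $1-\delta'$, Renegar's condition number is at most a fixed polynomial in $n$, $1/\sigma'$ and $1/\delta'$. We apply it after conditioning on the excess noise in $(A,b)$ and rescaling. Thus, for a solvable problem, the distance $\varrho$ to primal or dual infeasibility is at least $e^{-CL}$. Renegar's bounds [20] give
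$$
\|x^*\|,\ \|y^*\|\le\frac{\|b\|+\|c\|}\varrho+\frac{\|b\|\|c\|}{\varrho^2}\le e^{CL}.
$$

Next come two isolation arguments in the spirit of [23, 4]. If $i\notin B$, then $x^*$ solves the program without constraint $i$, which does not involve $b_i$. Hence $\mathbb P(0<s_i^*\le t)\le t/\sigma$. If $y_i^*>0$ and $c$ is replaced by $c+\xi a_i$ with $\xi>0$, then the dual solution becomes $y^*+\xi e_i$. Hence $\mathbb P(0<y_i^*\le t\mid A)\le t\|a_i\|/\sigma_1$.

Finally, fix $A$. Let $\mathcal D$ be the set of non-degenerate solvable $(b,c)$ for which $b,c,x^*,y^*$ have norms at most $e^{CL}$. For any two such pairs,
$$
\langle\Delta c,\Delta x^*\rangle-\langle\Delta b,\Delta y^*\rangle=-\langle\Delta y^*,\Delta s^*\rangle\ge0 .
$$
Therefore the map $(b,c)\mapsto(b-ty^*,c+tx^*)$ is injective on $\mathcal D$. It is locally linear, with Jacobian $\det(I+t^2A_B^{-1}A_B^{-T})\ge t^2\|A_B^{-1}\|^2$. For $t=e^{-CL}$ small enough, it decreases the Gaussian density at most by half. A change of variables gives $\mathbb E[t^2\|A_B^{-1}\|^2\mathbf 1_{\mathcal D}]\le2$, and Markov's inequality completes the proof. $\square$

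**Lemma 3.** *Outside a negligible event, $|b_i|\le3L$ and $\|a_i\|\le3L\sqrt d$ for all $i$. If $n\ge p$, then in addition:*

*(a) $\|\tilde A\|\le5\sqrt n$.*

*(b) If $n<\frac32d$, then (1.1) has no optimal solution.*

*(c) If $n\ge\frac32d$, then $\|A_Ju\|\ge\Theta^{-4}\sqrt n\,\|u\|$ for all $u$ and all $J$ with $|J|\ge0.9n$.*

*(d) For all $z\in\mathbb R^{d+1}$ and $\xi\in\mathbb R$,*
$$
\#\{i:(\tilde Az)_i\ge\xi-\sigma\|z\|/L\}\le C\,\#\{i:(\tilde Az)_i\ge\xi\}+CdL^2 .
$$

**Proof:** The first claim and (a) are standard Gaussian bounds.

(b) Write $A=\bar A+\sigma G$, where $\bar A$ is the mean. Since $\|\bar A\|_F^2<\frac32d$, there is a subspace $U\perp c$ of dimension at least $0.98d$ on which $\bar A$ has norm at most $13$. Let $P_U$ be the projection onto it. If $A^Ty=c$, then $\sigma\|P_UG^Ty\|\le13\|y\|$.

By Gordon's theorem [9], the minimum of $\|P_UG^Ty\|$ over unit $y\ge0$ has mean at least $\sqrt{\dim U-1}-\sqrt{n/2}\ge0.11\sqrt d$. By concentration, it exceeds $0.1\sqrt d>13/\sigma$ outside a negligible event. Then the dual is infeasible.

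(c) Put $t=\Theta^{-3}$. For fixed $J$ and unit $u$, we have $\mathbb P(\|A_Ju\|\le2t\sigma\sqrt n)\le(Ct)^{0.9n}$. Take a union over the $2^n$ sets $J$ and over a $(t\sigma/5)$-net of the sphere, which has size at most $(15/(t\sigma))^{2n/3}$. The total probability is at most $e^{-n}$. By (a), the bound extends from the net to the sphere.

(d) Let $\|z\|=1$ and $\Delta=\sigma/L$. A Gaussian variable $Z$ of deviation $\sigma$ and any mean satisfies
$$
\mathbb P(Z\ge\xi-2\Delta)\le C\,\mathbb P(Z\ge\xi+\Delta)+1/n,
$$
because its hazard rate is $O(\sqrt L/\sigma)$ wherever its tail exceeds $1/n$. By Chernoff's bound, each of the two corresponding counts is within a factor $2$ of its mean, up to an additive error $CdL^2$, except with probability $e^{-2dL^2}$. By (a), it suffices to check $e^{CdL}$ pairs $(z,\xi)$. $\square$

Let $\Omega$ be the event that (1.1) has an optimal solution and that the conclusions of Lemmas 2 and 3 hold.

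## 4. Local size of the tangent direction

In this section $\Omega$ holds. Put $\Sigma=1+\langle s,y\rangle\le Cn$.

**Lemma 4.** *For every $w$,*
$$
\alpha\|x\|^2+\beta\|y\|^2+\theta_0\langle s^*,y\rangle+\tau\langle s,y^*\rangle\le C\Sigma. \tag{4.1}
$$

**Proof:** Let $\tilde y=y+\epsilon_1b$. Then $A(x-\theta_0x^*)=\beta\tilde y-s+\theta_0s^*$ and $A^T(y-\tau y^*)=-\alpha x$. Pairing these equations and using (3.1), we get
$$
\begin{aligned}
\alpha\|x\|^2+\beta\langle y,\tilde y\rangle+\theta_0\langle s^*,y\rangle+\tau\langle s,y^*\rangle&=\langle s,y\rangle+\alpha\theta_0\langle x,x^*\rangle+\beta\tau\langle\tilde y,y^*\rangle\\
&\le\langle s,y\rangle+\sqrt\alpha\|x\|+\sqrt\beta\|\tilde y\| .
\end{aligned}
$$
It remains to note that $\beta\epsilon_1^2\|b\|^2\le n\epsilon_1\le\Sigma$. $\square$

Consequently $y_i$, $s_i$ and $1/y_i\le s_i/\epsilon_1$ are at most $e^{CL}$, as Lemma 1 requires.

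A *move* changes the logarithm of one coordinate of $w$ at unit speed. Dots denote derivatives along a move, and $\mathcal S=\max_i|\dot y_i|/y_i$ is its *speed*. Put $u=\dot x-(\dot\theta/\theta)x$ and $v=\dot y-(\dot\tau/\tau)y$. Differentiating (2.2), and eliminating $b$ and $c$ by (2.2) itself, we obtain
$$
\alpha u+A^Tv=g,\qquad D^{-1}v-Au=f, \tag{4.2}
$$
where
$$
g=\Big(\frac{\dot\tau}\tau-\frac{\dot\alpha}\alpha-\frac{\dot\theta}\theta\Big)\alpha x,\qquad f=\dot\psi(y)-\frac{\dot\theta}\theta s+\Big(\frac{\dot\theta}\theta-\frac{\dot\beta}\beta\Big)\beta y-\frac{\dot\tau}\tau D^{-1}y .
$$
Here $\dot\psi$ is the derivative through $\epsilon_1,\epsilon_2$ only, so $|\dot\psi(y_i)|\le s_i$. Thus $|f_i|\le C(ps_i+\beta y_i)$, and (4.1) gives $\|g\|^2/\alpha+\|f\|_D^2\le K\Sigma$.

From (4.2), $\alpha\|u\|^2+\|v\|_{D^{-1}}^2=\langle g,u\rangle+\langle f,v\rangle$. Applying Cauchy–Schwarz and then (4.2) again, we get
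$$
\|u\|_H^2+\|v\|_{H_*}^2\le K\Sigma. \tag{4.3}
$$

Define
$$
X=\max_i\frac{\|a_i\|_{H^{-1}}}{s_i+y_i},\qquad Y=\max_i\frac{\|e_i\|_{H_*^{-1}}}{s_i+y_i}.
$$
Then
$$
\mathcal S\le Kn,\qquad\mathcal S\le K\big(1+(X+Y)\sqrt\Sigma\big). \tag{4.4}
$$
The first bound follows from (4.3) and $\rho_iy_i^2\ge\epsilon_1/p$. For the second, use the definition of $Y$ if $y_i\ge s_i$. Otherwise, use $|v_i|\le(py_i/s_i)(|f_i|+|\langle a_i,u\rangle|)$.

Let $\lambda=\Theta^{10}$, and let $T\ge1$ be a parameter fixed in Section 7. No quantity $K$ before that section depends on $T$. Denote
$$
k=1+\sum_i\varphi_p(y_i),\qquad\ell=1+\sum_i\varphi_1(y_i),\qquad\chi=\sigma^2\operatorname{tr}(H+\lambda I)^{-1},
$$
$$
G_1=\frac{p^2n\epsilon_1}k,\qquad G_2=\frac{p^2\ell\epsilon_2}k,\qquad G_3=\beta+\chi+\frac{X^2}{T^2}.
$$
We call $w$ *balanced* if $G_1,G_2,G_3\in[\frac14,4]$. In this case $\Sigma\le2k$. Finally, put
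$$
z=(x,-\theta),\qquad r=\tilde Az=\beta y-s .
$$

The next lemma explains the two small terms of $\psi$: they prevent fast changes of the norms of $z$ and $y$.

**Lemma 5.** *Let $n\ge p$. There is $t_0\in[1/K,1/p]$ such that the following hold at every balanced $w$, for all $u\in\mathbb R^d$ and $v\in\mathbb R^n$.*

*(a) $\|u\|\le K\|z\|\,\|u\|_H/\sqrt k$.*

*(b) If $\max_iy_i\ge\frac12$, then some $j$ has $y_j\ge\frac12$ and $|v_j|\le Ky_j\|v\|_{H_*}$.*

*(c) If $k\ge8$, then some $j$ has $y_j\ge t_0$ and $|v_j|\le Ky_j\|v\|_{H_*}/\sqrt k$.*

**Proof:** (a) By Lemma 3(a), the set $J=\{i:|r_i|\le20\|z\|\}$ has at least $0.9n$ elements. For $i\in J$ we have $s_i\le C(1+\|z\|)$, and hence
$$
D_i^{-1}\le ps_i^2/\epsilon_1+2\le Kn(1+\|z\|)^2/k .
$$
Lemma 3(b,c) gives $\|u\|\le K(1+\|z\|)\|u\|_H/\sqrt k$. It remains to prove that $\|z\|\ge1/K$.

Suppose that $\|z\|\le\frac1{100}$. For $i\in J$ we have $s_i\le\beta y_i+20\|z\|$. Therefore $y_i\ge\frac1{10}$ and $D_i^{-1}\le Cp(\beta+\|z\|)$. Lemma 3(c) then gives $\chi+X^2\le K(\beta+\|z\|)$. Since $G_3\ge\frac14$, either $\|z\|\ge1/K$ or $\beta\ge1/K$. In the second case, (4.1) gives $k\ge n/K$. Then $\epsilon_1\ge1/K$, and $\|z\|\ge\beta\epsilon_1\ge1/K$.

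(b) We have $\rho_jy_j^2\ge\epsilon_2\varphi_1(y_j)/p$. So, for a nonempty set $S$ on which $y_j\ge1/K$,
$$
\min_{j\in S}\frac{v_j^2}{y_j^2}\le\frac{K\|v\|_{H_*}^2}{\epsilon_2|S|}\le\frac{K\ell}{k|S|}\|v\|_{H_*}^2. \tag{4.5}
$$
For $S=\{j:y_j\ge\frac12\}$ we have $\ell\le|S|+2k\le3k|S|$, and (b) follows.

(c) By (4.5), it suffices to show that $\ell\le C|S|$ for $S=\{j:y_j\ge t_0\}$. If $\|z\|\le\frac1{100}$, then $|S|\ge0.9n$, as shown in (a). So let $\|z\|>\frac1{100}$. Then $\|x\|+\theta_0\ge\frac1{200}$, and (4.1) gives $\alpha\le Ck\le C\ell$.

We claim that $d\le K_1\ell$ for some $K_1=\Theta^C$. This is clear if at least $d/2$ indices have $y_i\ge\frac12$. Otherwise, the corresponding rows vanish on a subspace $U$ of dimension at least $d/2$. All other rows have $D_i\le4p\varphi_1(y_i)$. Hence the compression of $H+\lambda I$ to $U$ has trace at most $Kd\ell$. By Cauchy–Schwarz, $\operatorname{tr}(H+\lambda I)^{-1}\ge d/(K\ell)$. Since $\chi\le4$, the claim follows.

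The indices with $y_i<p\epsilon_1$ contribute at most $2np\epsilon_1\le16\ell/p$ to $\ell$. Those with $p\epsilon_1\le y_i<t_0$ have $r_i\ge-s_i\ge-1-CL/p$. On the other hand, $r_i\ge-1+4/p$ implies $y_i\ge1/p$, and hence $i\in S$. Since $CL/p\le\sigma\|z\|/L$, Lemma 3(d) bounds the number of indices with $p\epsilon_1\le y_i<t_0$ by $C|S|+CdL^2$. Therefore
$$
\ell\le1+|S|+16\ell/p+Ct_0(|S|+K_1L^2\ell).
$$
Choosing $t_0=1/K$ small enough, we get $\ell\le2+C|S|$. Since $\ell\ge k/2\ge4$, this proves (c). $\square$

## 5. Conditional distribution of the data

In Sections 5 and 6, $n\ge p$ and the control $w$ is fixed in advance.

**Lemma 6.** *Given $(x,y)$, the matrix $\tilde A$ lies in the affine space*
$$
\{\tilde A:\ A^Ty=\tau c-\alpha x,\ \tilde Az=r\}.
$$
*Its conditional density on this space is proportional to its Gaussian density multiplied by $\det H$.*

**Proof:** The pair $(x,y)$ is the unique zero of the map
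$$
(A^Ty+\alpha x-\tau c,\ \ Ax-\theta b+\psi(y)-\beta y).
$$
The Jacobian determinant of this map in $(x,y)$ is $\pm\det H/\det D$. The map is affine in $\tilde A$. Its linear part depends only on $(x,y)$, and it is surjective because $y\ne0$ and $\theta>0$. Hence the normal Jacobian of $\tilde A\mapsto(x,y)$ equals $1/\det H$ times a function of $(x,y)$. The statement follows from the coarea formula. $\square$

From now on we condition on $(x,y)$. Let the columns of $\Phi$ form an orthonormal basis of $z^\perp$, and let $N$ consist of the first $d$ columns of $\Phi^T$. Then $N^TN=I-xx^T/\|z\|^2$, so $N$ is invertible. Put
$$
\omega(u)=\frac{\langle x,u\rangle}{\|z\|^2},\qquad\kappa=\|NH^{-1}N^T\| .
$$
On $\Omega$, at a balanced point, Lemma 5(a) gives
$$
|\omega(u)|\le K\|u\|_H/\sqrt k. \tag{5.1}
$$

Let $m=\lceil L^2\rceil$. A *block* is an index set $J$ with $2\le|J|\le m+2$. Let the columns of $W$ form an orthonormal basis of $y_J^\perp$, and put $\Gamma=W^T\tilde A_J\Phi$. Then
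$$
W^TA_Ju=\Gamma Nu+\omega(u)W^Tr_J. \tag{5.2}
$$
If $|J|=2$, then $W$ is a unit vector $\pi$ and $\Gamma$ is a row $\gamma^T$.

When working with a block, we also condition on the rows outside $J$ and on $\tilde A_J^Ty_J$. Objects determined by all these data are called *fixed*. Only $\Gamma$ remains random.

Let $\mathbb P_0$ be the law of $\Gamma$ without the factor $\det H$. Under $\mathbb P_0$, the entries of $\Gamma$ are independent Gaussians of deviation $\sigma$, and the mean of $\Gamma$ has Frobenius norm at most $\sqrt{|J|}$. The factor $\det H$ is a positive polynomial in $\Gamma$ of degree at most $2|J|$. Gaussian hypercontractivity [12] gives $\|P\|_{L^2}\le3^{\deg P}\|P\|_{L^1}$ for every polynomial $P$. By Cauchy–Schwarz,
$$
\mathbb P(E)\le9^{|J|}\,\mathbb P_0(E)^{1/2}.
$$
In particular, an event of $\mathbb P_0$-probability $O(e^{-10m})$ is negligible.

Thus, for a fixed matrix $M$, a fixed $Q\succeq0$ and a fixed subspace $V$ with $\dim V\le3$, the following hold outside a negligible event:
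$$
\|\Gamma M\|_F\le m\|M\|_F, \tag{5.3}
$$
$$
\big|\|\gamma\|_Q^2-\sigma^2\operatorname{tr}Q\big|\le m^2\|Q\|_F\qquad\text{if }|J|=2, \tag{5.4}
$$
$$
\|\Gamma\zeta\|\ge\tfrac\sigma2\|\zeta\|\ \text{ for all }\zeta\in V\qquad\text{if }|J|=m. \tag{5.5}
$$
The first is Gaussian concentration, and the second is the Hanson–Wright inequality [24]. For the third, consider the images of an orthonormal basis of $V$. Each is within distance $\sigma$ of the span of the others with $\mathbb P_0$-probability at most $(C/m)^{(m-3)/2}$.

We also need a small-ball bound. If $\gamma$ is Gaussian with any mean and covariance $\varsigma^2I$, then the Laplace transform gives, for all $t,t'>0$,
$$
\mathbb P_0\big(\|\gamma\|_Q^2\le t\big)\le e^{t/t'}\det(I+2\varsigma^2Q/t')^{-1/2}. \tag{5.6}
$$

Define the fixed matrices
$$
H_J=\alpha I+\sum_{i\notin J}D_ia_ia_i^T,\qquad Q_J=N(H_J+\lambda N^TN)^{-1}N^T\preceq I/\lambda .
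$$
The difference $Q_J-N(H+\lambda I)^{-1}N^T$ is positive semidefinite, of rank at most $|J|+1$ and of norm at most $1/\lambda$. Also, $\operatorname{tr}N(H+\lambda I)^{-1}N^T$ is below $\operatorname{tr}(H+\lambda I)^{-1}$ by at most $1/\lambda$. Hence, also for $J=\emptyset$,
$$
|\sigma^2\operatorname{tr}Q_J-\chi|\le(|J|+1)/\lambda. \tag{5.7}
$$
At a balanced point, this gives $\operatorname{tr}Q_J\le5/\sigma^2$ and $\|Q_J\|_F\le3/(\sigma\Theta^5)$.

**Lemma 7.** *Let $\mu\in\{0,\lambda\}$, let $g,f$ depend only on $(x,y)$, and let*
$$
(\alpha I+\mu N^TN)u+A^Tv=g,\qquad D^{-1}v-Au=f. \tag{5.8}
$$
*For every block $J$ there is a fixed subspace $V$ with $\dim V\le3$ such that*
$$
Nu-(\lambda-\mu)Q_JNu+Q_J\Gamma^TW^Tv_J\in V. \tag{5.9}
$$

**Proof:** Eliminating the components of $v$ outside $J$, we get
$$
(H_J+\mu N^TN)u+A_J^Tv_J=g-\sum_{i\notin J}D_if_ia_i ,
$$
and the right-hand side is fixed. By (5.2), $A_J^Tv_J$ differs from $N^T\Gamma^TW^Tv_J$ by a combination of the fixed vectors $x$ and $A_J^Ty_J$. Multiply the equation by $N(H_J+\lambda N^TN)^{-1}$. $\square$

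**Lemma 8.** *Outside a negligible event, if $\Omega$ holds, $w$ is balanced and $\max_iy_i\ge t_0$, then $X^2\le K(1+\kappa)$.*

**Proof:** Let $y_1$ be the largest component of $y$, and let $\|u\|_H=1$. Then $|\langle a_1,u\rangle|\le D_1^{-1/2}\le K$ and $|r_1|\le Ky_1$.

For $i\ne1$, take $J=\{1,i\}$, so that $\pi$ is proportional to $y_1e_i-y_ie_1$. By (5.3),
$$
\langle\gamma,Nu\rangle^2\le\|\gamma\|_{Q_J}^2\big(\|u\|_{H_J}^2+\lambda\|Nu\|^2\big)\le K(1+\kappa).
$$
Now (5.1) and (5.2) give $|\langle a_i,u\rangle|\le K\sqrt{1+\kappa}+K(s_i+y_i)$. $\square$

## 6. Dimension-free bounds

We treat separately the cases of many and of few undecided indices. In both theorems, $T$ is assumed to exceed a sufficiently large $K$.

**Theorem 1.** *There is $k_*=\Theta^C$ with the following property. Fix $w$ and a move through it. Outside a negligible event, if $\Omega$ holds, $w$ is balanced and $k\ge k_*$, then $\mathcal S\le K$.*

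**Proof:** *Step 1: an estimate for the modified system.* We show that, for given $g,f$, the solution of (5.8) with $\mu=\lambda$ satisfies
$$
\|Nu\|^2\le\frac Kk\big(\|u\|_H^2+\|v\|_{D^{-1}}^2\big) \tag{6.1}
$$
outside a negligible event.

Let $|J|=m$. By (5.9), $\zeta=Nu+Q_J\Gamma^TW^Tv_J$ belongs to $V$. Apply (5.5) to $\zeta$, and (5.3) to $M=Q_J^{1/2}$. Together with (5.2), this gives
$$
\|Nu\|\le K\big(\|\Gamma Nu\|+\|v_J\|\big)\le K\big(\|A_Ju\|+|\omega(u)|\,\|r_J\|+\|v_J\|\big). \tag{6.2}
$$

We now choose $J$ at random. Let $\mathcal M=\{i:p\epsilon_1\le y_i\le2\}$. The other indices contribute at most $8k/p+1$ to $k$, so $\sum_{\mathcal M}\varphi_p(y_i)\ge k/2$. On $\mathcal M$ we have $s_i\le C$ and $|r_i|\le C$. Since $\varphi_p(y_i)\le s_iy_i$, we also have $\varphi_p(y_i)\le K\min\{D_i,D_i^{-1}\}$ there.

Draw $m$ indices independently from $\mathcal M$, with probabilities proportional to $\varphi_p(y_i)$. This law depends only on $y$. Each of the following fails with probability at most $\frac14$ over the draw.

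- The indices are distinct. This uses $k\ge4m^2$.
- The estimates (5.3) and (5.5) used above hold. By Fubini's theorem and Markov's inequality, this is so outside a negligible set of data.
- $\|A_Ju\|^2+\|v_J\|^2\le\frac Kk(\|u\|_H^2+\|v\|_{D^{-1}}^2)$. This is Markov's inequality.

Hence some $J$ has all three properties, and (6.1) follows from (6.2) and (5.1).

*Step 2: removing the modification.* Apply (6.1) with $g=N^Te_j$ and $f=0$, for $j=1,\dots,d$. Then $Nu=Q_\emptyset e_j$ and $\|v\|_{D^{-1}}^2\le\|u\|_H^2\le\langle Q_\emptyset e_j,e_j\rangle$. Summing over $j$, we get
$$
\|Q_\emptyset\|_F^2\le\frac Kk\operatorname{tr}Q_\emptyset\le\frac1{4\lambda^2},
$$
if $k_*$ is large enough. Since $Q_\emptyset^{-1}=(NH^{-1}N^T)^{-1}+\lambda I$, we obtain $\kappa\le1/\lambda$. By Lemmas 5(c) and 8, $X\le K\le T/10$. Therefore
$$
\beta+\chi\ge\tfrac15. \tag{6.3}
$$

Now let $(u,v)$ be the tangent direction (4.2). Let $u_\lambda$ come from (5.8) with the same right-hand side and $\mu=\lambda$. The proof of (4.3) applies to this system too, so (6.1) gives $\|Nu_\lambda\|\le K$. Since $H(u-u_\lambda)=\lambda N^TNu_\lambda$, we have $\|Nu\|\le(1+\lambda\kappa)\|Nu_\lambda\|\le K$. Also $|\omega(u)|\le K$, by (5.1) and (4.3).

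*Step 3: individual coordinates.* Take any pair $J=\{i,j\}$, and put $Q=Q_J$ and $\nu=\langle\pi,v_J\rangle$. By (5.9) with $\mu=0$, the vector $\zeta=(I-\lambda Q)Nu+\nu Q\gamma$ belongs to $V$. By (5.3), $|\langle\gamma,\zeta\rangle|\le2m\|\zeta\|$ and $\|Q\gamma\|\le m\|Q\|_F$. Combining this with (5.4) and (5.7), we get
$$
|\langle\gamma,Nu\rangle+\chi\nu|\le K\|Nu\|+\big(3m^2\|Q\|_F+3/\lambda\big)|\nu|\le K+\frac{|\nu|}{100}.
$$
Put $\xi=(D^{-1}+\chi I)v-f-\omega(u)r$. By (5.2) and (4.2), the left-hand side equals $|\langle\pi,\xi_J\rangle|$. Thus, simultaneously for all pairs,
$$
|y_j\xi_i-y_i\xi_j|\le K(y_i+y_j)+\tfrac1{100}|y_jv_i-y_iv_j| .
$$

By Lemma 5(c) and (4.3), we can choose $j$ with $y_j\ge t_0$ and $|v_j|\le Ky_j$. For this index, $|\xi_j|\le Ky_j$. Dividing by $y_j$, we get $|\xi_i|\le K(1+y_i)+|v_i|/100$ for every $i$. Hence
$$
\big(\rho_i+\beta+\chi-\tfrac1{100}\big)|v_i|\le K(s_i+y_i).
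$$
By (6.3) and (2.3), the coefficient on the left is at least $(s_i+y_i)/(py_i)$. So $|v_i|\le Ky_i$. $\square$

For small $k$ we shall use (4.4). Balance already gives $X\le2T$, so it remains to bound $Y$.

**Theorem 2.** *Fix $w$. Outside a negligible event and an event of probability $K/T^6$, if $\Omega$ holds and $w$ is balanced, then $Y\le KT$.*

**Proof:** Order the indices so that $y_1\ge y_2\ge\dots$, and put $J_0=\{2,\dots,m+1\}$. If $\beta\ge\frac1{12}$ or $y_1<\frac12$, then all $D_i\le K$, and $Y\le K$. Otherwise, $G_3\ge\frac14$ and Lemma 8 imply that
$$
\chi\ge\tfrac1{12}\qquad\text{or}\qquad\kappa\ge T^2/K. \tag{6.4}
$$
For $v\in\mathbb R^n$, write $v'=v-(v_1/y_1)y$.

*Step 1: the indices in $J_0$.* Take the block $\{1,j\}$ with $j\in J_0$, and regard $\pi$ as a vector in $\mathbb R^n$. Put
$$
D_\pi=\langle D\pi,\pi\rangle,\qquad\hat a=A^TD\pi/D_\pi,\qquad H_\pi=H-D_\pi\hat a\hat a^T\succeq\alpha I .
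$$
The matrix $A$ is a fixed matrix plus $\pi\gamma^TN$. Therefore $H_\pi$ is fixed, and $\hat a=N^T(\gamma+\gamma_0)$ with a fixed $\gamma_0$.

Let $M=NH_\pi^{-1}N^T$ and $\Xi=D_\pi^{-1}+\|\gamma+\gamma_0\|_M^2$. The rank-one update formulas give
$$
\det H=\Xi\,D_\pi\det H_\pi,\qquad\|\pi\|_{H_*^{-1}}^2=1/\Xi .
$$
So the true law of $\gamma$ has density $\Xi/\mathbb E_0\Xi$ with respect to $\mathbb P_0$, and $\mathbb E_0\Xi\ge\sigma^2\operatorname{tr}M$. By (5.6),
$$
\mathbb P(\Xi\le T^{-2})\le\frac{e}{T^2\sigma^2\operatorname{tr}M}\,\det(I+2\sigma^2T^2M)^{-1/2}. \tag{6.5}
$$

Note that $M\succeq NH^{-1}N^T$ for every value of $\gamma$. If the second inequality in (6.4) holds for some $\gamma$, then $\|M\|\ge T^2/K$, and (6.5) is at most $K/T^6$. If the first one does, then $M\succeq M'=N(H+\lambda I)^{-1}N^T$, where $\|M'\|\le1/\lambda$ and $\operatorname{tr}M'\ge\frac1{20}$. The determinant is then at least $\det(I+\lambda M')\ge2^{\lambda/20}$, and (6.5) is negligible.

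Thus, outside the permitted events,
$$
|v_j'|\le2T\|v\|_{H_*}\qquad\text{for all }j\in J_0\text{ and all }v. \tag{6.6}
$$

*Step 2: the case where $D_j^{-1}<1/(8mT^2)$ for all $j\in J_0$.* We extend (6.6) to any index $i>m+1$. Take the block $J=\{1,i\}\cup J_0$. Let $U$ be the orthogonal complement of $x$ and $A_J^Ty_J$. Define the fixed matrix $M_U\succeq0$ by
$$
\|g\|_{M_U}=\max\{\langle g,u\rangle:\ u\in U,\ \|u\|_{H_J}\le1\}.
$$
Then $H_J^{-1}-M_U$ has rank at most two.

Put $M=NM_UN^T$ and $\gamma_j=\Gamma^TW^Te_j$. For $u\in U$ and $j\in J$, (5.2) gives $\langle a_j,u\rangle=\langle\gamma_j,Nu\rangle$. Also, by Cauchy–Schwarz,
$$
\langle A_J^Tv_J',u\rangle=\langle A^Tv,u\rangle-\sum_{j\notin J}v_j\langle a_j,u\rangle\le\|v\|_{H_*}\|u\|_{H_J}.
$$
Therefore
$$
\Big\|v_i'\gamma_i+\sum_{j\in J_0}v_j'\gamma_j\Big\|_M\le\|v\|_{H_*}. \tag{6.7}
$$

Obtain $Q\preceq M$ by lowering the $m-3$ largest eigenvalues of $M$ to the smallest of them. If $d<m-3$, set $Q=0$. Then $\operatorname{tr}Q\ge(m-3)\|Q\|$.

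Under $\mathbb P_0$, the vector $\gamma_i$ has covariance $\varsigma^2I$ with $\varsigma^2=\sigma^2(1-y_i^2/\|y_J\|^2)\ge\sigma^2/2$. If $Q\neq0$, apply (5.6) with $t=\sigma^2\operatorname{tr}Q/C$ and $t'=\sigma^2\|Q\|/C$. The resulting bound is $(e^2/C)^{(m-3)/2}\le e^{-10m}$ for large $C$. Together with (5.3), we get, outside a negligible event,
$$
\|\gamma_i\|_Q^2\ge\sigma^2\operatorname{tr}Q/C,\qquad\|\Gamma Q^{1/2}\|_F^2\le m^2\operatorname{tr}Q. \tag{6.8}
$$

We need a lower bound for $\operatorname{tr}Q$. Choose a unit vector $(\bar v_j)_{j\in J_0}$ such that $g=\sum\bar v_ja_j$ satisfies $(H_J^{-1}-M_U)g=0$, and $\sum\bar v_j\gamma_j$ is orthogonal to the eigenvectors whose eigenvalues were lowered. These are at most $m-1$ linear conditions on $m$ unknowns.

Put $\bar v_1=\bar v_i=0$, and $\bar v_j=-D_j\langle a_j,H_J^{-1}g\rangle$ for $j\notin J$. Then
$$
\|\bar v\|_{H_*}^2=\sum_{j\in J_0}\frac{\bar v_j^2}{D_j}+\|g\|_{H_J^{-1}}^2\le\frac1{8mT^2}+\Big\|\sum_{j\in J_0}\bar v_j\gamma_j\Big\|_Q^2\le\frac1{8mT^2}+m^2\operatorname{tr}Q .
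$$
On the other hand, (6.6) gives $1\le4mT^2\|\bar v\|_{H_*}^2$. Hence $\operatorname{tr}Q\ge1/(KT^2)$.

Let $\|v\|_{H_*}=1$. From (6.6)–(6.8) and $Q\preceq M$, we get $|v_i'|\le KT$, now for all $i$. Using the index $j$ of Lemma 5(b), we obtain $|v_1|/y_1\le(|v_j|+|v_j'|)/y_j\le KT$. Therefore $|v_i|\le KT(1+y_i)$ for all $i$.

*Step 3: the case where $D_j^{-1}\ge1/(8mT^2)$ for some $j\in J_0$.* Let $\|v\|_{H_*}=1$. By (2.3) and the ordering, $D_i\le p^2D_j$ for all $i\ge m+1$. So $|v_i|\le KT$ for these indices.

Let $j'$ be the smaller of $m+1$ and the index given by Lemma 5(b). Then $y_{j'}\ge\frac12$, $|v_{j'}|\le KTy_{j'}$ and $|v'_{j'}|\le2T$. Hence $|v_1|/y_1\le KT$, and (6.6) gives $|v_i|\le KT(1+y_i)$ for $i\le m+1$.

In both cases, $Y\le KT$. $\square$

## 7. Global convergence and finite termination

For a piece of a grid edge, let $\mathcal V=\int(1+\mathcal S)\,dt$. By (2.3), the logarithms of $y_i$, $s_i$, $D_i$, $k$ and $\ell$ change along this piece by at most $Cp\mathcal V$. So $H$ and $H_*$ change by a factor at most $e^{Cp\mathcal V}$ in the semidefinite order. The same factor bounds the changes of $X$, $Y$ and $G_1,G_2,G_3$.

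Call an edge *short* if $\mathcal V\le1/(C_2p)$. The constant $C_2$ is chosen so that all these quantities change by a factor at most $1.01$, and each $\ln y_i$ changes by at most $\frac1{10p}$. By Lemma 1, on $\Omega$ the corrector succeeds across every short edge.

Now fix
$$
h=\frac1{K_hT},\qquad T=\frac{K_T}{\sqrt\delta},
$$
where first $K_h$ and then $K_T$ are chosen as sufficiently large powers of $\Theta$. The grid has at most $KT^4$ nodes, where this $K$ does not depend on $K_T$.

**Lemma 9.** *Outside an event of probability $\delta/2$, the following hold on $\Omega$.*

*(a) If $n<p$, then all edges are short.*

*(b) All edges on which $\alpha\ge R^2/2$ and $\beta\ge\frac14$ are short, and all correctors in the initialization succeed.*

*(c) If $n\ge p$, then every edge incident to a node with $G_1,G_2,G_3\in[\frac12,2]$ is short.*

**Proof:** Part (a) follows from the first bound in (4.4).

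(b) In this region, (4.1) and (4.3) give $\|Ax\|\le p^{-2}$ and $\|Au\|\le1$. Hence $|v_i|\le(|f_i|+1)/(\rho_i+\frac14)\le Ky_i$, and the edges are short.

Moreover, $|\psi(y_i)-\beta y_i|=|\theta b_i-\langle a_i,x\rangle|\le CL/p^2$. The function $\psi(t)-\beta t$ has slope below $-\frac14$. So $|y_i-\eta|\le CL/p^2$, and Lemma 1 applies.

(c) Apply Theorem 2 at all nodes. The total failure probability is at most $KT^4/T^6\le\delta/4$, plus a negligible amount.

Apply Theorem 1 at each point of each edge. By Fubini's theorem and Markov's inequality, outside a negligible event the points at which it fails have total length at most $h/n$ on every edge.

Follow an edge from the given node as long as $\mathcal V\le1/(C_2p)$. All points on this piece are balanced and satisfy $X+Y\le KT$. Where $k<k_*$, (4.4) gives $\mathcal S\le KT$. Where $k\ge k_*$, we have $\mathcal S\le K$, except on a set of length $h/n$, on which $\mathcal S\le Kn$. Thus $\mathcal V\le KTh<1/(C_2p)$, and the piece is the whole edge. $\square$

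**Lemma 10.** *On $\Omega$, the test in Step a) succeeds at every accepted point whose node has $\alpha\beta\le R^{-13}$.*

**Proof:** Let $B$ be the basis from (3.1). By (4.1), $\sum_{i\notin B}y_i\le CnR/\theta_0$ and $\alpha\|x\|\le C\sqrt n/(R\theta_0)$. Since
$$
A_B^T(y_B-\tau y_B^*)=-\alpha x-\sum_{i\notin B}y_ia_i ,
$$
we get $\|y-\tau y^*\|_\infty\le R^3/\theta_0$. At such a node $\tau\theta_0\ge R^{9/2}$. Hence $y_i\ge\tau/(2R)$ for $i\in B$, and $y_i\le\tau R^{-3/2}$ for $i\notin B$. By Lemma 1, an accepted point has the same $d$ largest components. $\square$

The last tool is Browder's theorem [5]. Let $\mathcal Q$ be a compact convex set in a Euclidean space, and let $\Psi:[0,1]\times\mathcal Q\to\mathcal Q$ be continuous. Then $\{(t,q):\Psi(t,q)=q\}$ has a connected subset that meets both $t=0$ and $t=1$.

**Theorem 3.** *Under Assumption 1, for every $\delta\in(0,1)$, method (2.4) calls the corrector at most*
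$$
O\Big(\Big(\frac1\sigma\ln\frac{2n}{\sigma\delta}\Big)^{C}\delta^{-2}\Big)
$$
*times. Any basis that it returns is optimal. The probability that (1.1) has an optimal solution and the method does not return an optimal basis is at most $\delta$.*

**Proof:** The corrector is called at most nine times per node, and there are $KT^4=\Theta^C\delta^{-2}$ nodes. By Lemmas 2, 3 and 9, it suffices to show that the method succeeds when $\Omega$ and the conclusions of Lemma 9 hold.

By Lemmas 9(b) and 10, we only need a path of short edges from an initial node to one of the faces $\alpha=R^{-16}$ or $\beta=R^{-16}$. For $n<p$, this follows from Lemma 9(a). Let $n\ge p$.

Let $\hat G$ be the multilinear interpolation, in logarithmic coordinates, of the values $(\ln G_1,\ln G_2,\ln G_3)$ at the nodes. Put $q=(\ln\epsilon_1,\ln\epsilon_2,\ln\beta)$, and let $\Pi$ be the projection onto the box of these three coordinates. Apply Browder's theorem to the map $q\mapsto\Pi(q-\hat G)$, with parameter $\ln\alpha$. We obtain a connected set $\mathcal C$ of fixed points that joins the faces $\alpha=R^2$ and $\alpha=R^{-16}$.

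Both $k/n$ and $k/\ell$ lie in $[\frac1{n+1},2]$. So, for $l=1,2$, we have $G_l<1$ on the lower face of $\epsilon_l$ and $G_l>1$ on its upper face. Also $G_3>1$ for $\beta=2$. Hence $\hat G=0$ at every fixed point with $\beta>R^{-16}$. On the face $\alpha=R^2$ we have $G_3=\beta+O(1/R)$, so the fixed points on it have $\beta\ge\frac12$.

Among the closed grid cells that meet $\mathcal C$, choose a chain $Z_0,\dots,Z_M$ such that:

- consecutive cells share a node;
- $Z_0$ contains a fixed point with $\alpha=R^2$;
- $Z_M$ is the first cell that touches the face $\alpha=R^{-16}$ or the face $\beta=R^{-16}$.

Every cell $Z_j$ with $j<M$ contains a zero of $\hat G$. The cell $Z_0$ contains an initial node, and its edges are short by Lemma 9(b).

Suppose that $j<M$ and that all edges of $Z_j$ are short. Any two of its nodes are at most four edges apart, and $\hat G$ vanishes somewhere in the cell. Hence $G_1,G_2,G_3\in[1.01^{-4},1.01^4]$ at all its nodes.

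Each node of $Z_{j+1}$ is at most four edges from a node shared with $Z_j$. Applying Lemma 9(c) edge by edge, we see that $G_1,G_2,G_3\in[1.01^{-8},1.01^8]$ at all nodes of $Z_{j+1}$, and that all its edges are short. By induction, the required path exists. $\square$

**Corollary 1.** *Under Assumption 1, an optimal basis of (1.1), if there is one, is found with probability at least $1-\delta$ by a parallel algorithm in the real number model whose depth is bounded by (1.2). Its work is polynomial in $n$, $1/\sigma$ and $1/\delta$. In particular, the depth is polylogarithmic in $n$ whenever $1/\sigma$ and $1/\delta$ are.*

**Proof:** A corrector call or a basis test consists of one matrix inversion, $O(L)$ matrix products and componentwise operations, and at most one sorting. Each of these has polynomial work and depth polynomial in $L$. For the inversion, see [6]. $\square$
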